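\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Condition}
\numberwithin{equation}{section}

\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\def\s{\sigma}
\def\a{\alpha}
\def\ep{\varepsilon}
\def\K{\mathsf K}
\def\cK{\mathcal K}
\def\M{\mathcal M}
\def\V{\mathcal V}
\def\Pl{\mathcal P}
\def\T{\mathbb T}
\def\tr{t_{\mathrm{rec}}}
\def\tc{t_{\mathrm c}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[The dynamical glass transition on random graphs]{The dynamical glass transition of continuous spin models on generalized random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider spins in a compact metric space, coupled by a continuous pair potential along the edges of a quenched generalized random graph. We work in the paramagnetic phase, where the quenched and annealed pressures agree.

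We prove the prediction of the cavity method that the dynamical glass transition in this phase occurs exactly at the reconstruction threshold of the limiting tree. Below the threshold the stationary Glauber dynamics decorrelates in bounded time. Above it the Gibbs measure shatters into exponentially many well separated clusters, and decorrelation takes exponential time. We also identify the plateau of the time correlation function on all diverging subexponential time scales. No large parameter, monotonicity or convexity is assumed, and continuous symmetries are allowed.
\end{abstract}

\maketitle

\section{Introduction}

On a sparse random graph a typical spin has few neighbors, and yet mean-field predictions can be exact. For the ferromagnetic Ising model this is well understood. The pressure and critical exponents are known in the quenched setting \cite{DM,DGH} and in the annealed one \cite{DGGHP}, and slow dynamics at low temperature is explained by a bottleneck in the magnetization \cite{MoS,Dom}. Dommers, K\"ulske and Schriever \cite{DKS} computed the annealed pressure on generalized random graphs for general compact spin spaces. They described its phase transitions by a functional fixed point equation.

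For general interactions, physicists predict a further transition which no pressure detects. While the quenched and annealed pressures are still equal and analytic, the Gibbs measure should break into exponentially many pieces, and local dynamics should be trapped in one of them for an exponentially long time. This is the \emph{dynamical glass transition}, also called clustering or shattering. M\'ezard and Montanari \cite{MM} identified its predicted location with the \emph{reconstruction threshold}, beyond which distant spins on the limiting tree retain information about the root; see also \cite{KMRSZ}.

Part of this picture is rigorous. Montanari and Semerjian \cite{MS} bounded correlation times from both sides in terms of point-to-set correlation lengths. Their inequalities show that the correlation time diverges in the reconstruction phase, but they give at most a logarithmic lower bound on it. Reconstruction on the graph and on the tree are related in \cite{CEJKK}. Exponential bottlenecks have been obtained from annealed estimates or from frozen variables \cite{MS,ACO,Mol}. These arguments apply some way beyond the reconstruction threshold, and reach it asymptotically when a parameter such as the number of colors is large. For dense models see \cite{AMS}. The exact clustering threshold is known for random linear equations, where it is a combinatorial core threshold \cite{AM,IKKM}.

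In this paper we prove the prediction, with the exact threshold, for the pair interactions of \cite{DKS} that are continuous and have a paramagnetic phase. We are not aware of an earlier proof for any such model with a nonempty glassy interval, including the Potts antiferromagnet on the Erd\H os--R\'enyi graph.

\subsection{Results}
We multiply all vertex weights by a connectivity parameter $t$. Let $\tc$ be the point up to which both pressures take the paramagnetic value, and let $\tr$ be the reconstruction threshold.

\subsubsection{Shattering, exponential relaxation, the plateau}
Theorem~\ref{thm:shatter} states that for every $t\in(\tr,\tc)$ all but an exponentially small part of the Gibbs measure is carried by clusters of exponentially small mass, at linear distance from each other. In particular the spectral gap of the Glauber dynamics is exponentially small.

Theorem~\ref{thm:dyn} concerns the stationary time correlation function $C_G(T)$ on a graph with $N$ vertices. The tree defines a nondecreasing order parameter $q(t)$, which is zero below $\tr$ and positive above it. At every continuity point $t<\tc$ of $q$ we prove that
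\[
C_G(T_N)\longrightarrow q(t)\quad\text{in probability, whenever } T_N\to\infty \text{ and }\log T_N=o(N).
\]
Thus the correlation time jumps from $O(1)$ to $e^{cN}$ at $\tr$. Proposition~\ref{pro:potts} gives examples with $\tr<\tc$. We make no claim about hard constraints or about $t\ge\tc$.

\subsubsection{Stability of the fixed point, a gap for pairs of configurations}
Belief propagation started from a typical configuration produces a system of messages, which we use to label its cluster. The main step, Theorem~\ref{thm:gap}, shows that two such labels are either equal or a fixed distance apart.

We compute the messages on a slightly diluted graph and keep the other edges in reserve. For almost every dilution the tree recursion is linearly stable (Proposition~\ref{pro:stable}). It follows that the messages can be recovered exactly from noisy copies. A second label within mean square distance $D$ of a known one therefore carries only $O(DN)$ units of information, so it can hardly be correlated with the reserved edges. Reserved edges are statistically indistinguishable from the others, and hence the messages entering a vertex are almost independent. Linear stability then forces $D=0$.

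The transfer from a planted to a quenched model is due to Achlioptas and Coja-Oghlan \cite{ACO}. The upper bound on $C_G$ follows the idea of \cite{MS}. Entropy estimates for noisy versions of processes on random graphs were used by Backhausz and Szegedy \cite{BS} to study eigenvectors.

\section{Quenched, annealed and planted models}

\subsection{Model definitions}
Vertex $u\in[N]$ has a weight $w_u>0$, and $l_N=\sum_uw_u$.

\begin{defn}
The \emph{generalized random graph} $G=([N],E_N)$ with connectivity $t>0$ contains each edge $uv$ independently with probability
\[
p_{uv}=p_{uv}(t)=\frac{tw_uw_v}{l_N+tw_uw_v}.
\]
Its law is denoted by $Q$. An event holds \emph{with high probability} if its $Q$-probability tends to one.
\end{defn}

Let $(E,\dist)$ be a compact metric space, $\a$ a probability measure on $E$ with full support, and $\Phi$ a continuous symmetric function on $E\times E$. The following is assumed throughout.

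\begin{con}\label{con}
\begin{enumerate}[(i)]
\item The empirical law of the weights converges weakly to the law of a variable $W$, and $\frac1N\sum_uw_u^2\to\E W^2\in(0,\infty)$.
\item The integral $\int e^{\Phi(\s,\tau)}\a(d\tau)$ does not depend on $\s$.
\end{enumerate}
\end{con}

Part (i) gives $\max p_{uv}\to0$ and $\sum p_{uv}^2=O(1)$. Part (ii) says that a constant solves the mean-field equation of \cite{DKS}. It holds whenever $\Phi$ and $\a$ are invariant under a transitive group. We add a constant to $\Phi$ so that $K=e^\Phi$ satisfies $\int K(\s,\tau)\a(d\tau)=1$, and fix $\kappa\in(0,1)$ with $\kappa\le K\le1/\kappa$. The Gibbs measure on $E^N$ is
\[
\mu_G(dx)=\frac1{Z_G}\prod_{uv\in E_N}K(x_u,x_v)\,\a^N(dx).
\]

\begin{defn}
The \emph{static threshold} $\tc$ is the supremum of all $t_1$ such that, for every $t\le t_1$, the quenched pressure $\frac1NQ(\log Z_G)$ and the annealed pressure $\frac1N\log Q(Z_G)$ both tend to $0$.
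\end{defn}

For the Potts antiferromagnet this is the condensation threshold of \cite{CKPZ}.

In the \emph{Glauber dynamics} $x(T)$ each spin is resampled at rate one from its conditional law under $\mu_G$. We start it from $\mu_G$ and write $P_T$ for its semigroup. Put $\phi_x(u,v)=K(x_u,x_v)-1$ and
\[
C_G(T)=\sum_{u,v}\frac{w_uw_v}{l_N^2}\,\E\big[\phi_{x(0)}(u,v)\,\phi_{x(T)}(u,v)\,\big|\,G\big].
\]
This correlation function is insensitive to global symmetries, along which a system of continuous spins can drift. By reversibility it is nonnegative and nonincreasing.

\subsection{Reconstruction on trees}
Write $\K\beta(\s)=\int K(\s,\tau)\beta(d\tau)$, and let $\cK$ be the image under $\K$ of the probability measures on $E$. It is a compact convex subset of $C(E)$, with the supremum norm $\|\cdot\|$. The formula
\[
\ell(\K\beta,\K\beta')=\beta(\K\beta')=\beta'(\K\beta)
\]
defines a continuous function on $\cK^2$, affine in each argument. For a $\cK$-valued random variable $X$ with independent copies $X_1,X_2$, let
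\[
q[X]=\E(\ell(X_1,X_2)-1)^2 .
\]
This quantity does not increase when $X$ is replaced by a conditional expectation.

In the \emph{broadcast process} on a Galton--Watson tree the root $o$ has a spin of law $\a$. Each child of a vertex with spin $\s$ independently receives a spin of law $K(\s,\tau)\a(d\tau)$. Write $|i|$ for the generation of $i$, and let
\[
m^R=\E\big[K(\cdot,x_o)\,\big|\,\text{the tree},\ (x_i)_{|i|\ge R}\big]\in\cK .
\]
This is a backward martingale, and it depends on the spins in generation $R$ only. Its limit $m$ is the \emph{message} of the root. The messages $m_v$ of the subtrees satisfy the fixed point equation
\begin{equation}\label{eq:BP}
m_v(\s)=\frac{\int K(\s,\tau)\prod_{j}m_j(\tau)\,\a(d\tau)}{\int\prod_{j}m_j(\tau)\,\a(d\tau)},
\end{equation}
where $j$ runs over the children of $v$. Let $\pi$ be the law of $m$, let $\M$ be its support, and let $\V\subset C(E)$ be the closed linear span of $\M$. We shall often use the following fact.
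\begin{equation}\label{eq:dens}
\parbox{0.82\textwidth}{Given everything outside the subtree of a vertex, the law of that subtree and its spins has a density in $[\kappa,1/\kappa]$ with respect to the broadcast law.}
\end{equation}

\begin{lem}\label{lem:sep}
Suppose that the offspring numbers $0$ and $1$ have positive probability. Then $1\in\M$, and \eqref{eq:BP} maps $\M^n$ into $\M$ for every possible offspring number $n$. If $g_1,g_2\in\M$ and $\ell(g_1,\cdot)=\ell(g_2,\cdot)$ on $\M$, then $g_1=g_2$.
\end{lem}

\begin{proof}
By \eqref{eq:dens} the joint law of the messages of $n$ children is equivalent to $\pi^{\otimes n}$. This gives the first two claims. In particular $\K(g\a)\in\M$ for $g\in\M$. Since $\ell(g_1,\K(g\a))=\a(g_1g)$, the function $g_1-g_2$ is orthogonal to $\M$ in $L^2(\a)$, and hence to itself.
\end{proof}

Let $W^*$ be the size-biased version of $W$. Let $\T_t$ be the Galton--Watson tree in which each vertex has an independent weight $W^*$ and Poisson$(tW^*)$ children. Its mean offspring number is finite.

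\begin{defn}
Let $q(t)=q[m]$ for the tree $\T_t$, and $\tr=\inf\{t:q(t)>0\}$.
\end{defn}

The function $q$ is nondecreasing. By Lemma~\ref{lem:sep}, $q(t)=0$ if and only if $m=1$ a.s. This in turn holds if and only if the tail of the process is independent of $x_o$. So $\tr$ is the usual reconstruction threshold.

\subsection{Representation via the planted model}
Under the \emph{planted law} $\Pl$ of $(G,x)$ the configuration $x$ has law $\a^N$. Given $x$, the edges are independent with probabilities $p_{uv}K(x_u,x_v)$. Put $H(x)=l_N^{-1}\sum_{u<v}w_uw_v\phi_x(u,v)$. A Taylor expansion gives
\begin{equation}\label{eq:RN}
\frac{d\Pl}{d(Q\otimes\a^N)}=e^{-tH(x)+o(N)}\prod_{uv\in E_N}K(x_u,x_v),
\qquad Q(Z_G)=e^{O(1)}\a^N(e^{tH}),
\end{equation}
where the first formula holds uniformly over graphs with $O(N)$ edges.

Call a sequence of events \emph{negligible} if its probability is at most $e^{-cN}$ for some $c>0$ and all large $N$. Suppose that $f(G,x)$ changes by $O(1)$ when one edge or one spin is changed. Then $\{|f-\E f|>\ep N\}$ is negligible under both $\Pl$ and $Q\otimes\a^N$. Indeed, given $x$ this is Bernstein's inequality for the edge exposure martingale. The conditional mean changes by $O(1+w_u)$ with $x_u$, so the bounded differences inequality applies to it \cite{McD}.

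Let $L(G,x)$ be the law of the weighted graph with its spins, rooted at a uniform vertex. We use the topology of local weak convergence. Under $\Pl$ it converges to the law $\Lambda_*$ of the broadcast process on $\T_t$, modified so that the root has weight $W$ \cite{BJR,vdH}. Applying the concentration bound to local test functions that vanish near vertices of large degree, we see that $\{L(G,x)\notin U\}$ is $\Pl$-negligible for each neighborhood $U$ of $\Lambda_*$.

\begin{pro}\label{pro:transfer}
Let $t<\tc$.
\begin{enumerate}[(i)]
\item If $B$ is $\Pl$-negligible, then for some $c>0$, with high probability, $\mu_G\{x:(G,x)\in B\}\le e^{-cN}$.
\item If an event $A$ depends only on $G$ and on independent randomness, and is $Q$-negligible, then it is $\Pl$-negligible.
\end{enumerate}
\end{pro}

\begin{proof}
We may restrict to graphs with $O(N)$ edges. Take $t_1\in(t,\tc)$. By \eqref{eq:RN} and H\"older's inequality,
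\[
Q\big(Z_G\,\mu_G(B)\big)\le e^{o(N)}\a^N(e^{t_1H})^{t/t_1}\,\Pl(B)^{1-t/t_1}=e^{o(N)}\Pl(B)^{1-t/t_1}.
\]
Since $\frac1N\log Z_G\to0$ in $Q$-probability, (i) follows.

Suppose that $\Pl(\log Z_G)\ge\ep N$ along a subsequence. Then $\{\log Z_G\le\ep N/2\}$ is $\Pl$-negligible along it, which contradicts (i). So $\{\log Z_G>\ep N\}$ is $\Pl$-negligible for every $\ep>0$. The same holds for $\{tH<-\ep N\}$, by bounded differences. Outside these two events, \eqref{eq:RN} bounds the $\Pl$-probability of $A$ by $e^{3\ep N}Q(A)$.
\end{proof}

\section{Stability of the functional fixed point equation}

In this section the tree is any Galton--Watson tree with finite mean offspring number $\bar n$ that satisfies the hypothesis of Lemma~\ref{lem:sep}. Its vertices may carry i.i.d.\ marks, sampled jointly with their offspring numbers. For a random function $X$ on $E$ put
\[
\tn{X}^2=\sup_\s\E X(\s)^2 .
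\]
If $X$ is a difference of two $\cK$-valued variables, then equicontinuity and Chebyshev's inequality give
\begin{equation}\label{eq:cheb}
\mathrm P(\|X\|>\ep)\le C_\ep\tn X^2 .
\end{equation}

\subsection{Linear response}
Given the first $k$ generations of the tree, let $\Psi_k$ be the $k$-fold iterate of \eqref{eq:BP}. It maps inputs $(g_i)_{|i|=k}$ in $\cK$ to an output in $\cK$.

Fix $i$ in generation $k$, with parent $v$. Let $\langle\cdot\rangle_i$ be the Gibbs expectation on the generations $0,\dots,k-1$ in which each input other than $g_i$ acts as a factor on the spin of its parent. With $\langle\cdot\,;\cdot\rangle_i$ denoting covariance, define
\[
a_i(g)=\langle g(x_v)\rangle_i,\qquad B_ig=\langle K(\cdot,x_o)\,;g(x_v)\rangle_i,\qquad
L_i=\sup_{g\in\V,\ \|g\|\le1}\|B_ig\| .
\]
The number $L_i$ is bounded by a constant. It is continuous in the other inputs and does not depend on $g_i$. As a function of its $i$-th input alone,
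\begin{equation}\label{eq:mob}
\Psi_k(g)=\Psi_k(1)+B_ig/a_i(g).
\end{equation}

\begin{lem}\label{lem:one}
There are $C_0<\infty$ and $\theta<1$, depending only on $\kappa$, such that the following holds when all inputs but the $i$-th are fixed.
\begin{enumerate}[(i)]
\item $\|\Psi_k(g)-\Psi_k(\tilde g)\|\le C_0\theta^k\|g-\tilde g\|$ for $g,\tilde g\in\cK$.
\item $\tn{\Psi_k(g)-\Psi_k(\tilde g)}^2\le C_0L_i^2\tn{g-\tilde g}^2$ for random $g,\tilde g\in\cK\cap\V$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:mob},
\[
\Psi_k(g)-\Psi_k(\tilde g)=\frac{B_i(g-\tilde g)}{a_i(g)}-\frac{a_i(g-\tilde g)\,B_i\tilde g}{a_i(g)a_i(\tilde g)},
\]
and $a_i\ge\kappa$ on $\cK$. Under $\langle\cdot\rangle_i$ the spins on the path from $o$ to $v$ form a Markov chain. Each of its kernels is proportional to $K(\s,\tau)\beta(d\tau)$ for a probability measure $\beta$, and so it dominates $\kappa^2\beta$. Hence $\|B_ig\|\le C(1-\kappa^2)^{k-1}\|g\|$, which gives (i).

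For (ii), the Hahn--Banach theorem represents $g\mapsto B_ig(\s)$ on $\V$ by a measure of total variation at most $L_i$. Also $a_i$ is a probability measure, and $\|B_i\tilde g\|\le L_i/\kappa$. Now apply Jensen's inequality to both terms.
\end{proof}

\begin{defn}
Let $\rho_k=\E\sum_{|i|=k}L_i^2$, where the inputs are the messages of the broadcast process. The tree is \emph{stable} if $\rho_k\to0$.
\end{defn}

\begin{pro}\label{pro:stable}
Keep each edge of the tree independently with probability $p$. For almost every $p\in(0,1)$ the component of the root is stable.
\end{pro}

\begin{proof}
All quantities refer to the percolated tree. Let $m^{R,i}$ be the value of $m^R$ after the subtree of $i$ is removed. It is a conditional expectation of $m^R$. With $\|\cdot\|_2$ the norm of $L^2(\a)$, Russo's formula therefore gives
\[
\frac d{dp}\E\|m^R\|_2^2=\frac1p\E\sum_{1\le|i|\le R}\|m^R-m^{R,i}\|_2^2 .
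\]
The integral of the left side is at most $\kappa^{-2}$. By Fatou's lemma, \eqref{eq:mob} and \eqref{eq:dens}, for almost every $p$,
\begin{equation}\label{eq:star}
\sum_k\rho_k^*<\infty,\qquad\text{where }\ \rho_k^*=\E\sum_{|i|=k}\int\|B_ig\|_2^2\,\pi(dg).
\end{equation}
Fix such a $p$. We pass from $\rho_k^*$ to $\rho_k$ by using the compactness of $\K$ at both ends of the path.

Let $j$ be a child of $i$. Let $\beta$ be the probability measure proportional to $\a$ times the messages of the siblings of $j$. Integrating out $x_i$ gives
\[
B_jg=B_i\,\K\big((g-a_j(g))\beta\big)\big/a_i(\K\beta).
\]
By Lemma~\ref{lem:sep} and linearity, $g\mapsto\K(g\beta)$ preserves $\V$. Hence $L_j\le\kappa^{-1}\sup_{f\in\mathcal C}\|B_if\|$, where $\mathcal C$ is the compact set of functions $\K\gamma\in\V$ with $\|\gamma\|_{TV}\le2$. The vectors $\int\chi(g)g\,\pi(dg)$ with bounded $\chi$ are dense in $\V$, and finitely many of them approximate $\mathcal C$ to any given precision. So for every $\ep>0$,
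\begin{equation}\label{eq:leaf}
L_j^2\le\ep L_i^2+C_\ep\int\|B_ig\|^2\,\pi(dg).
\end{equation}

Next let $|i|\ge2$. Let $a_i',B_i',L_i'$ refer to the subtree of the child of $o$ that contains $i$. Let $g'\in\cK$ be the output of that subtree when $g_i=1$. Then
\[
\langle g(x_v)\mid x_o=\s\rangle_i=a_i'(g)+B_i'g(\s)/g'(\s).
\]
For $g\in\M$ it follows that $B_ig=\K\gamma$ with $\|\gamma\|_{TV}\le CL_i'$. Since $K$ is uniformly continuous and $\a$ has full support, for every $\ep'>0$,
\begin{equation}\label{eq:root}
\|B_ig\|^2\le\ep'(L_i')^2+C_{\ep'}\|B_ig\|_2^2 .
\end{equation}

The number of children of $i$ is independent of $B_i$, and $\E\sum_{|i|=k}(L_i')^2=\bar n\rho_{k-1}$. Choosing first $\ep$ and then $\ep'$ small in \eqref{eq:leaf} and \eqref{eq:root}, we obtain
\[
\rho_{k+1}\le\tfrac14\rho_k+\tfrac14\rho_{k-1}+C\rho_k^*\qquad(k\ge2).
\]
Together with \eqref{eq:star} this gives $\rho_k\to0$.
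\end{proof}

\subsection{Recovery from partial observations}
An \emph{observation} $Y$ is a function of the marked tree, of the messages at all its vertices, and of independent noise. All messages are measurable with respect to the tree and the tail of the spins. Therefore $\E[K(\cdot,x_o)\mid Y]=\E[m\mid Y]$. Put
\[
\Delta(Y)=\tn{m-\E[m\mid Y]}^2 .
\]
Let $Y^{(k)}$ consist of the shape of the tree up to generation $k$, together with the observations $Y_i$ of the subtrees with $|i|=k$.

\begin{lem}\label{lem:contract}
If the tree is stable, there are $k$ and $\ep_0>0$ such that $\Delta(Y)\le\ep_0$ implies $\Delta(Y^{(k)})\le\frac12\Delta(Y)$.
\end{lem}

\begin{proof}
Let $\tilde m_i=\E[m_i\mid Y_i]\in\cK\cap\V$. By Bayes' rule, $\E[m\mid Y^{(k)}]=\Psi_k((\tilde m_i))$. Replacing the inputs $\tilde m_i$ by $m_i$ one at a time yields a martingale that ends at $m$. Its increments are orthogonal, so Lemma~\ref{lem:one}(ii) and \eqref{eq:dens} give
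\[
\Delta(Y^{(k)})\le\frac{C_0}\kappa\,\Delta(Y)\,\E\sum_{|i|=k}\tilde L_i^2 .
\]
Here $\tilde L_i$ is $L_i$ evaluated at the mixed inputs. By \eqref{eq:cheb} and dominated convergence, the last expectation tends to $\rho_k$ as $\Delta(Y)\to0$. Choose $k$ with $C_0\rho_k<\kappa/4$.
\end{proof}

\begin{cor}\label{cor:noise}
If the tree is stable, there are $\s_1,\dots,\s_n\in E$ and $\gamma>0$ with the following property. Let $\hat m_v=(m_v(\s_a))_{a\le n}+\gamma\zeta_v$, with independent standard Gaussian vectors $\zeta_v$. Then all messages are a.s.\ measurable functions of the tree and of $(\hat m_v)_{v\ne o}$.
\end{cor}

\begin{proof}
Let $Y$ consist of the tree and all $\hat m_v$. By equicontinuity, $\Delta(Y)\le\ep_0$ if the points $\s_a$ are dense enough and $\gamma$ is small. Since $Y$ determines $Y^{(k)}$, we have $\Delta(Y)\le\Delta(Y^{(k)})\le\frac12\Delta(Y)$. Hence $\Delta(Y)=0$. Apply this to every proper subtree, and use \eqref{eq:BP} at the root.
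\end{proof}

\begin{cor}\label{cor:prune}
Suppose that the tree is stable. Declare a vertex blocked when its mark lies in a given set of probability $\eta$, and remove all descendants of blocked vertices. The message $\bar m$ of the pruned tree satisfies $\liminf_{\eta\to0}q[\bar m]\ge q[m]$.
\end{cor}

\begin{proof}
Let $Y_0=m$. Let $Y_{j+1}$ record the pruned tree up to generation $k$, which vertices of earlier generations are blocked, and the observations $Y_j$ of its vertices in generation $k$. If no vertex of generation less than $k$ is blocked, then $Y_{j+1}$ determines $Y_j^{(k)}$. Thus $\Delta(Y_{j+1})\le\frac12\Delta(Y_j)+C\eta$ as long as $\Delta(Y_j)\le\ep_0$. For small $\eta$ it follows that $\Delta(Y_j)\le2C\eta$ for all $j$.

By the Markov property, $\E[m\mid Y_j]=\E[\bar m^{jk}\mid Y_j]$. So $q[\bar m^{jk}]\ge q[\E[m\mid Y_j]]$. As $\eta\to0$ the right side tends to $q[m]$, uniformly in $j$. Now let $j\to\infty$.
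\end{proof}

\section{A gap for pairs of typical configurations}\label{sec:gap}

\subsection{Diluted messages and attainable laws}\label{sec:dilute}
Fix $t>\tr$ and $0<q'<q(t-)$. Give each edge an independent mark $\xi_e$, uniform on $[0,t]$. For parameters $s<t_0<t$ and $M$, we call an edge \emph{reserved} if $\xi_e>t_0$, \emph{kept} if $\xi_e\le t_0$, and \emph{open} if $\xi_e\le s$. A vertex of a rooted tree is \emph{blocked} if its weight exceeds $M$, or if more than $M$ kept edges lead to its children. The \emph{active tree} is the open component of the root, with the descendants of blocked vertices removed.

We choose the parameters so that the active tree of $\T_t$ is stable and has $q[m]>q'$. To do so, use Proposition~\ref{pro:stable} to pick $s_1<t$ with $\T_{s_1}$ stable and $q(s_1)>q'$. Take $t_0\in(s_1,t)$. By Corollary~\ref{cor:prune} we have $q[m]>q'$ for $s=s_1$ and large $M$. We take $M$ not to be an atom of $W$. Finally, increasing $s$ does not decrease $q[m]$, and almost every $s\in(s_1,t_0)$ is stable by Proposition~\ref{pro:stable}.

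From now on the messages, and $\pi,\M,\rho_k,\Psi_k$, refer to this active tree. It has at most $M$ children per vertex.

\begin{defn}
A law $\Lambda$ of a rooted weighted tree with two spin configurations $x,x'$ is \emph{attainable} if both marginals equal $\Lambda_*$ and the following holds along a subsequence. There are events $A_N$ with $\Pl(A_N)=e^{-o(N)}$, and configurations $x'=x'(G,x)$, such that
\[
L(G,x,x')\to\Lambda\quad\text{and}\quad |E_N|/N\to t\E W/2,\qquad\text{uniformly on }A_N .
\]
\end{defn}

Let $\Lambda$ be attainable, and add independent edge marks. As a local limit of finite graphs, $\Lambda$ satisfies the mass transport principle \cite{AL}.

A \emph{branch} $b$ consists of two pieces of data. The first is a rooted tree $h$ of kept edges, with its weights, marks and spins $x$. The second is the family of messages $m'_v$, computed from $x'$ and directed towards the root. We write $m$ and $m'$ for the messages of $x$ and $x'$ at the root. Note that $m$ is a function of $h$.

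Let $\nu$ be the law of the branch formed by the kept component of the root, under $\Lambda$ biased by the weight of the root. Let $\Gamma$ be the law of the two branches $(b_1,b_2)$ on either side of the root edge, under the edge-rooted version of $\Lambda$. Let $\Gamma_1$ be its first marginal. These branches do not involve the mark of the root edge. Hence
\begin{equation}\label{eq:same}
\parbox{0.82\textwidth}{$\Gamma$ is the law seen across a reserved edge, and also the law seen across a kept edge.}
\end{equation}
Under both $\nu$ and $\Gamma_1$, the tree $h$ is the broadcast process on $\T_{t_0}$. Under both, the marked tree with the messages $m'_v$ has the same law as the marked tree with the messages $m_v$. Define
\begin{align*}
d(\Lambda)^2&=\iint\big(\ell(m_1,m_2)-\ell(m'_1,m'_2)\big)^2\,\nu(db_1)\nu(db_2),\\
D(\Lambda)&=\max_{\Pi\in\{\nu,\Gamma_1\}}\ \sup_\s\ \E_\Pi\Var_\Pi\big(m'(\s)\mid h\big).
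\end{align*}

\begin{thm}\label{thm:gap}
There is $\delta_0>0$ such that every attainable $\Lambda$ has $d(\Lambda)=0$ or $d(\Lambda)\ge\delta_0$.
\end{thm}

The proof takes up the rest of this section. Constants do not depend on $\Lambda$.

\subsection{Entropy estimates}
Let $S(\cdot\,|\,\cdot)$ denote relative entropy. We use the variational formula
\begin{equation}\label{eq:var}
S(\beta\,|\,\beta')=\sup_F\big\{\beta(F)-\beta'(e^F-1)\big\}.
\end{equation}
Let $\Gamma^\otimes$ be the probability measure $K(x_{o_1},x_{o_2})\,\nu(db_1)\nu(db_2)$, where $o_1,o_2$ are the two roots.

\begin{lem}\label{lem:edge}
$S(\Gamma\,|\,\Gamma^\otimes)\le CD(\Lambda)$.
\end{lem}

\begin{proof}
Replace the messages $m'_v$ of a branch by the noisy vectors $\hat m'_v$, $v\ne o$, of Corollary~\ref{cor:noise}. This gives laws $\hat\nu$, $\hat\Gamma$ and $\hat\Gamma^\otimes$. By that corollary, one measurable map takes $\hat\Gamma$ to $\Gamma$ and $\hat\Gamma^\otimes$ to $\Gamma^\otimes$. It therefore suffices to bound $S(\hat\Gamma\,|\,\hat\Gamma^\otimes)$. In \eqref{eq:var} we may take $F$ to be bounded, continuous, symmetric, and dependent on finitely many generations.

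Fix such an $F$ and $\ep>0$. By the definition of $D=D(\Lambda)$, there is a bounded continuous local function $c(h)\in\mathbb R^n$ such that, for all large $R$,
\[
\E_{\Gamma_1}\sum_{a\le n}\big(m'^{R}(\s_a)-c_a(h)\big)^2\le n(D+\ep).
\]
We compare two laws of a finite marked graph with spins $x$ and with a vector on each directed kept edge. Local functions get an arbitrary fixed value where the relevant neighborhood is not a tree.
\begin{itemize}
\item Under $\Pl_1$, the pair $(G,x)$ has law $\Pl(\cdot\mid A_N)$. The vector is $(m'^R(\s_a))_a+\gamma\zeta$, computed from $x'(G,x)$ in the kept tree behind the edge.
\item Under $\Pl_0$, the pair $(G,x)$ has law $\Pl$. The vector is $c(h)+\gamma\zeta$, computed in the same tree.
\end{itemize}
In both cases the marks and the noise are independent of $(G,x)$. By \eqref{eq:same} and the formula for the relative entropy of Gaussian laws,
\[
S(\Pl_1\,|\,\Pl_0)\le o(N)+N\,t_0\E W\,\frac{n(D+\ep)}{2\gamma^2}.
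\]

Let $\mathcal F$ be generated by $x$, the kept edges, their marks and the vectors. Let $F_{uv}$ be $F$ evaluated on the kept neighborhoods of $u$ and $v$. It is $\mathcal F$-measurable. Under $\Pl_0$, given $\mathcal F$, the reserved edges are independent. Their probabilities are
\[
r_{uv}=(1+o(1))(t-t_0)\,w_uw_vK(x_u,x_v)/l_N,
\]
except that $r_{uv}=0$ if $uv$ is a kept edge. Therefore
\[
X=\sum_{uv\text{ reserved}}F_{uv}-\sum_{u<v}r_{uv}(e^{F_{uv}}-1)
\]
satisfies $\Pl_0(e^X)\le1$. By \eqref{eq:var}, $\Pl_1(X)\le S(\Pl_1\,|\,\Pl_0)$.

On $A_N$ the degrees are uniformly integrable, since their means converge. So local convergence gives, as $N\to\infty$ and then $R\to\infty$,
\[
\frac1N\Pl_1(X)\longrightarrow\frac{(t-t_0)\E W}2\Big(\hat\Gamma(F)-\hat\Gamma^\otimes(e^F-1)\Big).
\]
Let $\ep\to0$ and take the supremum over $F$.
\end{proof}

Let $\partial_k$ be generation $k$ of the active tree, and $h_i$ the subtree of $h$ at $i$. For $\Pi\in\{\nu,\Gamma_1\}$, let $\Pi_k$ be the law of $(h,(m'_i)_{i\in\partial_k})$. Let $\Pi_k^\otimes$ be the law with the same $h$-marginal under which, given $h$, the $m'_i$ are independent with laws $\nu(m'\in\cdot\mid h_i)$.

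\begin{lem}\label{lem:depth}
$S(\Pi_k\,|\,\Pi_k^\otimes)\le C_kD(\Lambda)$ for every $k\ge1$.
\end{lem}

\begin{proof}
Put
\[
J(h_1,b_2)=S\big(\Gamma(m'_1\in\cdot\mid h_1,b_2)\ \big|\ \nu(m'\in\cdot\mid h_1)\big).
\]
By the chain rule and Lemma~\ref{lem:edge}, $\Gamma(J)\le CD$. Order $\partial_k$ by the edge marks. The chain rule also gives
\[
S(\Pi_k\,|\,\Pi_k^\otimes)=\E_\Pi\sum_{i\in\partial_k}S\big(\Pi(m'_i\in\cdot\mid h,(m'_j)_{j<i})\ \big|\ \nu(m'\in\cdot\mid h_i)\big).
\]

Move the root to the edge between $i$ and its parent, so that $b_1$ is the branch of $i$. If $\Pi=\Gamma_1$, take the old root edge to be kept, as \eqref{eq:same} allows. By mass transport, the measure $\E_\Pi\sum_{i\in\partial_k}$ becomes $\Gamma$, with an independent mark on the new root edge and a weighted sum over the positions of the old root in $b_2$. The weights depend only on $h_2$ and that mark. Their sum is at most a constant $C_k'$, because the vertices on the path to the old root have weight at most $M$ and kept degree at most $M+1$.

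The messages $m'_j$ with $j\in\partial_k\setminus\{i\}$ point towards the new root edge, so they are part of $b_2$. Hence the conditioning variables $(h,(m'_j)_{j<i})$ are determined by $h_1$, $b_2$, the mark and the position of the old root. By convexity of relative entropy, the sum is at most $C_k'\Gamma(J)$.
\end{proof}

\subsection{Rigidity of nearby solutions}

\begin{pro}\label{pro:D}
There is $D_0>0$ such that no attainable $\Lambda$ has $0<D(\Lambda)<D_0$.
\end{pro}

\begin{proof}
Suppose that there is a sequence of attainable laws with $0<D\to0$. Asymptotic notation refers to this sequence. By Lemma~\ref{lem:depth} and \eqref{eq:var}, for bounded $F$ and every $z>0$,
\begin{equation}\label{eq:ent}
\Pi_k(F)\le\frac1z\Big(C_kD+\Pi_k^\otimes(e^{zF}-1)\Big).
\end{equation}

\emph{Step 1: large fluctuations are rare.} We claim that for every $\ep>0$ there is a $\cK$-valued function $c^\ep(h)$ with
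\begin{equation}\label{eq:nopeak}
\nu\big(\|m'-c^\ep(h)\|>\ep\big)=o(D).
\end{equation}
Let $c(h)=\E_\nu[m'\mid h]$. Choose $j$ with $C_0\theta^j/\kappa\le\ep/2$, and then $\ep'$ with $C_0M^j\ep'\le\ep/2$. Let $A$ be the event that $\|m'_i-c(h_i)\|>\ep'$ for at least two vertices $i\in\partial_j$.

By \eqref{eq:cheb} and \eqref{eq:dens}, $\nu_j^\otimes(A)=O(D^2)$. Taking $F=1_A$ and $z$ arbitrarily large in \eqref{eq:ent} gives $\nu_j(A)=o(D)$. Outside $A$, Lemma~\ref{lem:one}(i) shows that $m'=\Psi_j((m'_i))$ is within $\ep$ of $c^\ep(h):=\Psi_j((c(h_i)))$. This proves \eqref{eq:nopeak}.

\emph{Step 2: small fluctuations contract.} Fix $k$ with $C_0\rho_k<\kappa/8$, and let $\Pi\in\{\nu,\Gamma_1\}$. Put
\[
X=\Psi_k((m'_i))-\Pi_k^\otimes\big[\Psi_k((m'_i))\,\big|\,h\big].
\]
Under $\Pi_k^\otimes$ the inputs are independent given $h$. The Efron--Stein inequality, Lemma~\ref{lem:one}(ii) and \eqref{eq:dens} give, for all $\s$,
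\[
\Pi_k^\otimes\big(X(\s)^2\big)\le\frac{C_0D}\kappa\,\Pi_k^\otimes\Big(\sum_{i\in\partial_k}L_i^2\Big),
\]
where $L_i$ is evaluated at the inputs $m'$. Under $\Pi_k$ this bounded sum has mean $\rho_k$, because $x'$ is a broadcast process. By Lemma~\ref{lem:depth} and Pinsker's inequality, its mean under $\Pi_k^\otimes$ is $\rho_k+o(1)$. So eventually
\begin{equation}\label{eq:ES}
\sup_\s\Pi_k^\otimes\big(X(\s)^2\big)\le D/8 .
\end{equation}

Next, $\Pi_k^\otimes(\|X\|>\ep)=o(D)$ for every $\ep>0$. Indeed, apply \eqref{eq:nopeak} with a smaller $\ep$ to each input. Outside an event of $\Pi_k^\otimes$-probability $o(D)$, the output is then within $\ep/3$ of a function of $h$. By Markov's inequality its conditional mean is within $2\ep/3$ of that function, again outside an event of probability $o(D)$.

Take $z=4C_k$ and $\ep=z^{-1/2}$. Since $e^y-1\le2y$ on $[0,1]$, \eqref{eq:ent} and \eqref{eq:ES} give, uniformly in $\s$,
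\[
\E_\Pi\Var_\Pi(m'(\s)\mid h)\le\Pi_k\big(X(\s)^2\big)\le\frac D4+\frac D4+o(D).
\]
This holds for both choices of $\Pi$, which contradicts the definition of $D$.
\end{proof}

\begin{lem}\label{lem:zero}
If $D(\Lambda)=0$, then $d(\Lambda)=0$.
\end{lem}

\begin{proof}
Lemma~\ref{lem:edge} gives $\Gamma=\Gamma^\otimes$. Moreover each $m'_i$ is a function of $h_i$. So for every $k$, both $m$ and $m'$ are measurable with respect to the marked tree and $(h_i)_{i\in\partial_k}$. The conditional expectation of $K(\cdot,x_o)$ given these data is $m^k$. Letting $k\to\infty$, we get
\[
\E_\nu[K(\cdot,x_o)\mid m,m']=m .
\]
Hence the $\Gamma$-law of $(m_1,m'_1,m_2,m'_2)$ has density $\ell(m_1,m_2)$ with respect to its law under $\nu\otimes\nu$.

On the other hand, $x'$ is a broadcast process. So the $\Gamma$-law of $(m'_1,m'_2)$ has density $\ell(m'_1,m'_2)$ with respect to $\pi\otimes\pi$. It follows that
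\[
\E_{\nu\otimes\nu}\big[\ell(m_1,m_2)\,\big|\,m'_1,m'_2\big]=\ell(m'_1,m'_2).
\]
The two values of $\ell$ have the same second moment, so they are a.s.\ equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Suppose that $0<d\to0$ along a sequence of attainable laws. Passing to a subsequence, the $\nu$-law of $(m,m')$ converges to a coupling of $\pi$ with itself. On its support, $\ell(m_1,m_2)=\ell(m'_1,m'_2)$ for any two points $(m_1,m_1')$ and $(m_2,m_2')$. By Lemma~\ref{lem:sep} this support is the graph of a map $O:\M\to\M$. The map is continuous, because its graph is compact. Hence $\|m'-O(m)\|\to0$ in $\nu$-probability.

By \eqref{eq:same}, $\Gamma_1$ is the law of the kept component of the root, biased by the number of reserved edges there. The joint law of this number and the root weight does not depend on $\Lambda$, and the number is zero if the weight is. So $\Gamma_1$ is absolutely continuous with respect to $\nu$, uniformly in $\Lambda$. Thus $\|m'-O(m)\|\to0$ in $\Gamma_1$-probability as well.

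Since $O(m)$ is a function of $h$, we conclude that $D\to0$. By Proposition~\ref{pro:D}, eventually $D=0$. Then $d=0$ by Lemma~\ref{lem:zero}, a contradiction.
\end{proof}

\section{The dynamical transition}

\subsection{Construction of the clusters}
We keep the parameters of Section~\ref{sec:dilute}. For a configuration $x$ on $G$ and edge marks $\xi$, let $m_u^{R,\xi}(x)$ be the depth-$R$ message of the active tree rooted at $u$. We set it to $1$ if the ball of radius $R$ around $u$ is not a tree. Define
\[
\lambda_x(u,v,\xi,\xi')=\ell\big(m_u^{R,\xi}(x),m_v^{R,\xi'}(x)\big)-1 .
\]
We regard $\lambda_x$ and $\phi_x$ as elements of the space $L^2$ in which $u,v$ are independent with probabilities $w_u/l_N$, and $\xi,\xi'$ are independent markings. Its inner product and norm are written $(\cdot,\cdot)$ and $|\cdot|$. Put $q_R=q[m^R]\ge q'$.

\begin{pro}\label{pro:clusters}
Let $t>\tr$ and $0<\delta<\delta_0/4$. There are $R$, $c>0$ and sets $\Omega_G\subset E^N$ such that $\{x\notin\Omega_G\}$ is $\Pl$-negligible and, for large $N$ and all $x,x'\in\Omega_G$:
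\begin{enumerate}[(i)]
\item $|\lambda_x|^2$ and $(\lambda_x,\phi_x)$ are within $\delta$ of $q_R$;
\item if $\sum_u\dist(x_u,x'_u)\le cN$, then $|\lambda_x-\lambda_{x'}|<\delta$;
\item $|\lambda_x-\lambda_{x'}|\notin[\delta,3\delta]$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $\mathcal L$ be the compact set of laws of a tree with two configurations whose marginals both equal $\Lambda_*$. If $L(G,x,x')\to\Lambda\in\mathcal L$, then $|\lambda_x-\lambda_{x'}|$ converges to the analogue of $d(\Lambda)$ with $m^R$ in place of $m$. Choose $R$ so that this limit is within $\delta/2$ of $d(\Lambda)$ for all $\Lambda\in\mathcal L$. This is possible because the error is controlled by the marginals.

Let $\mathcal T_j$ be the set of $(G,x)$ with $L(G,x)$ within $1/j$ of $\Lambda_*$, and with $|E_N|/N$ within $1/j$ of $t\E W/2$. Its complement is $\Pl$-negligible. As $j,N\to\infty$, the laws $L(G,x,x')$ of pairs from $\mathcal T_j$ approach $\mathcal L$ uniformly.

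Property (i) holds on $\mathcal T_j$ for large $j$ and $N$. Indeed, for two independent broadcast trees, $\ell(m_1^R,m_2^R)$ is a conditional expectation of $K(x_{o_1},x_{o_2})$. Property (ii) holds for large $j$ and $N$ and small $c$. Otherwise we would find a limit in $\mathcal L$ with $x=x'$ along which $|\lambda_x-\lambda_{x'}|\ge\delta$.

Let $B_j$ be the set of $(G,x)\in\mathcal T_j$ for which some $(G,x')\in\mathcal T_j$ has $|\lambda_x-\lambda_{x'}|\in[\delta,3\delta]$. These sets decrease with $j$. Suppose that none of them is $\Pl$-negligible. Then $\Pl(B_j)\ge e^{-N_j/j}$ for a sequence $N_j$ that grows as fast as we like. Select $x'$ measurably on $B_j$. Covering $\mathcal L$ by finitely many small balls and diagonalizing, we find subevents of probability $e^{-o(N)}$ on which $L(G,x,x')$ converges uniformly. The limit is attainable and has $\delta/2\le d\le7\delta/2$. This contradicts Theorem~\ref{thm:gap}.

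So we may take $\Omega_G=\{x:(G,x)\in\mathcal T_j\setminus B_j\}$ for a large $j$.
\end{proof}

By (iii) and the triangle inequality, $|\lambda_x-\lambda_{x'}|<\delta$ is an equivalence relation on $\Omega_G$. We call its classes \emph{clusters}. By (ii) and compactness there are finitely many.

\begin{thm}[Shattering]\label{thm:shatter}
Assume Condition~\ref{con} and let $\tr<t<\tc$. There is $c>0$ such that, with high probability, there are disjoint sets $\mathcal C_1,\dots,\mathcal C_n\subset E^N$ with the following properties.
\begin{enumerate}[(i)]
\item $\mu_G(\bigcup_j\mathcal C_j)\ge1-e^{-cN}$.
\item $\mu_G(\mathcal C_j)\le e^{-cN}$ for every $j$.
\item $\sum_u\dist(x_u,x'_u)\ge cN$ whenever $x$ and $x'$ lie in different sets.
\end{enumerate}
In particular, the spectral gap of the Glauber dynamics is at most $e^{-cN/2}$.
\end{thm}

\begin{proof}
Take the clusters of Proposition~\ref{pro:clusters}, with $\delta$ so small that $\delta+\delta/\kappa\le q'/2$. Property (iii) holds by construction, and (i) follows from Proposition~\ref{pro:transfer}(i).

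For (ii), let $\mathcal C^*$ be a cluster of largest $\mu_G$-mass and pick $x^*\in\mathcal C^*$, both as functions of $G$. By Proposition~\ref{pro:transfer}(i) it suffices to show that $\{x\in\mathcal C^*\}$ is $\Pl$-negligible. On this event $(\lambda_{x^*},\phi_x)\ge q'/2$.

Fix $t_1\in(t,\tc)$. Realize $G$ by retaining each edge of a graph $G_1$ of connectivity $t_1$ with probability $p_{uv}(t)/p_{uv}(t_1)$. This gives the correct law under both $Q$ and $\Pl$. Let $F(u,v)$ be the average of $\lambda_{x^*}(u,v,\xi,\xi')$ over the marks, or $0$ if there is no cluster. Put
\[
X=\sum_{uv\in G_1\setminus G}F(u,v)-\frac{t_1-t}{l_N}\sum_{u<v}w_uw_vF(u,v).
\]
Under $Q$, given $G$, the edges of $G_1\setminus G$ are independent and $X$ has mean $o(N)$. So the event $A=\{X\ge(t_1-t)l_Nq'/8\}$ is $Q$-negligible. By Proposition~\ref{pro:transfer}(ii), applied at $t_1$, it is also $\Pl$-negligible.

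Under $\Pl$, given $(G,x)$, these edges are again independent, and $X$ has mean
\[
\tfrac12(t_1-t)\,l_N\,(\lambda_{x^*},\phi_x)+o(N).
\]
So $A$ has conditional probability $1-o(1)$ on $\{x\in\mathcal C^*\}$. This proves (ii).

Finally, take a union of clusters with mass in $[1/3,2/3]$. A single update cannot lead from one cluster to another. So the Dirichlet form of its indicator is at most $Ne^{-cN}$.
\end{proof}

\subsection{Time correlations}

\begin{thm}[The plateau]\label{thm:dyn}
Assume Condition~\ref{con} and let $t<\tc$. For every $\ep>0$ there are $T<\infty$ and $c>0$ such that, with high probability,
\[
q(t-)-\ep\ \le\ C_G(e^{cN})\ \le\ C_G(T)\ \le\ q(t)+\ep .
\]
In particular, correlations decay in bounded time if $t<\tr$, and they persist for an exponential time if $t>\tr$.
\end{thm}

\begin{proof}
For the lower bound we may assume that $t>\tr$. Take $q'$ close to $q(t-)$ and $\delta$ small. The stationary dynamics leaves $\Omega_G$ before time $T'$ with probability at most $(1+NT')\mu_G(\Omega_G^c)$. By Proposition~\ref{pro:transfer}(i) this is $o(1)$ for $T'=e^{cN}$ and small $c$, with high probability. As long as the dynamics stays in $\Omega_G$, it stays in one cluster.

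Regard $\lambda$ and $\phi$ as vector-valued functions in $L^2(\mu_G)$. Then $\|P_{T'}\lambda-\lambda\|\le\delta+o(1)$. By reversibility and Proposition~\ref{pro:clusters}(i),
\[
C_G(2T')^{1/2}=\|P_{T'}\phi\|\ge\frac{\langle\phi,P_{T'}\lambda\rangle}{\|\lambda\|}
\ge\frac{q_R-\delta-\delta/\kappa}{(q_R+\delta)^{1/2}}-o(1).
\]
Since $q_R\ge q'$, the lower bound follows.

For the upper bound, let $m^R$ now denote the message of the full tree. Consider a pair $u,v$ whose balls of radius $R$ are disjoint trees with at most $n$ edges each. With high probability the other pairs have total weight at most $\ep_n$, where $\ep_n\to0$ as $n\to\infty$.

Let $\E_{uv}$ denote conditional expectation under $\mu_G$, given the spins at distance at least $R$ from both $u$ and $v$. Then $\E_{uv}\phi(u,v)=\ell(m_u^R,m_v^R)-1$. The conditional measure has a density bounded above and below with respect to a product measure on at most $2n+2$ sites. Hence $\|f-\E_{uv}f\|^2\le C_n\mathcal E(f)$, where $\mathcal E$ is the Dirichlet form. For $f=P_T\phi(u,v)$ the spectral theorem gives $\mathcal E(f)\le\kappa^{-2}/T$. Therefore
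\[
\langle\phi(u,v),f\rangle\le\|\E_{uv}\phi(u,v)\|\,\|f\|+C_n'T^{-1/2}.
\]
By Proposition~\ref{pro:transfer}(i), Gibbs samples have local law $\Lambda_*$. Summing over $u,v$ and using the Cauchy--Schwarz inequality, we obtain
\[
C_G(T)\le\big((q[m^R]+o(1))\,C_G(2T)\big)^{1/2}+C_n'T^{-1/2}+\kappa^{-2}\ep_n .
\]
Now use $C_G(2T)\le C_G(T)$, and choose $R$, $n$ and $T$ large, in this order.
\end{proof}

\subsection{Potts antiferromagnet}
We finish by checking that the interval $(\tr,\tc)$ can be nonempty. Let $w_u=1$, so that $G$ is an Erd\H os--R\'enyi graph with asymptotic mean degree $t$. Let $\a$ be uniform on $n$ colors, and let
\[
K(\s,\tau)=\frac{1-b\,1_{\s=\tau}}{1-b/n},\qquad b=1-e^{-\beta}.
\]
Put $g(b)=b+(1-b)\log(1-b)=b^2/2+b^3/6+\cdots$.

\begin{pro}\label{pro:potts}
For fixed $\beta\in(0,\infty)$, as $n\to\infty$,
\[
\tr\le(1+o(1))\frac{n\log n}{g(b)},\qquad\tc\ge(1-o(1))\frac{n\log n}{b^2/2}.
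\]
In particular $\tr<\tc$ for all large $n$.
\end{pro}

\begin{proof}
Let $t=(1+\gamma)n\log n/g(b)$ with $\gamma>0$. Choose $\ep>0$ and $b'<(1-\ep)b$ with $(1+\gamma)g(b')>g(b)$. Let each vertex in generation $R$ announce its color. Let each earlier vertex announce a color that is announced least often by its children, with ties broken at random.

Suppose that the announcement of a child is its own color with probability $a\ge1-\ep$, and is uniform otherwise. Given the color of the parent, the counts of the colors are independent Poisson variables. The mean is $(1-ab+o(1))t/n$ for that color and at least $t/n$ for the others. The first count is below $(1-b')t/n$ with probability $1-o(1)$. Each other count is at most $(1-b')t/n$ with probability at most $e^{-g(b')t/n}=o(1/n)$. So for large $n$ the bound $a\ge1-\ep$ is passed on up to the root, for every $R$. Hence $t\ge\tr$.

The kernel $K-1$ is negative semidefinite, so $H\le O(1)$. Together with Jensen's inequality, \eqref{eq:RN} shows that the annealed pressure is $0$. The planted graph is a symmetric block model with second eigenvalue $\chi=-b/(n-b)$. Banks, Moore, Neeman and Netrapalli \cite{BMNN} proved that it is contiguous with respect to the Erd\H os--R\'enyi graph if
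\[
t<\frac{2\log(n-1)}{(n-1)\chi^2}.
\]
By \eqref{eq:RN}, $Z_G\ge e^{-\ep N}$ with $\Pl$-probability tending to one, for every $\ep>0$. For $t$ in this range the $Q$-probability of that event therefore stays away from zero. By concentration and Jensen's inequality the quenched pressure is $0$.
\end{proof}

\end{document}
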